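# Riemann–Roch in locally free class groups: localization, Vandiver's conjecture and regular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a finite group $G$ acts tamely on a projective scheme over $\mathbb Z$, coherent cohomology defines a class in the locally free class group of $\mathbb ZG$. We prove the input localization conjecture of Chinburg, Pappas and Taylor for this class, for all finite groups and in all dimensions, with an explicit constant and no regularity hypotheses. This includes Pappas's freeness conjecture for unramified covers. We also prove his conjecture that Vandiver's conjecture for $p$ is equivalent to the existence of normal integral bases for all unramified $\mathbb Z/p$-covers. Finally, we show that the same property for all $p$-groups characterizes the regular odd primes.

## 1. Introduction

### 1.1 The problem and previous results

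Let a finite group $G$ act on a projective scheme $X$ over $\mathbb Z$. Let $i:X'\hookrightarrow X$ be the reduced closed subscheme of points with nontrivial inertia group, and let $\mathfrak X$ be the formal completion of $X$ along $X'$. The action is *free* if $X'=\emptyset$. It is *tame* if the order of each inertia group is invertible in the residue field.

For a tame action and a coherent $G$-sheaf $\mathcal F$, the complex $R\Gamma(X,\mathcal F)$ is perfect over $\mathbb ZG$ (Chinburg [C]). It therefore has a class
$$\bar\chi(X,\mathcal F)\in \mathrm{Cl}(\mathbb ZG)=K_0(\mathbb ZG)/\langle \mathbb ZG\rangle .$$
This class vanishes exactly when $R\Gamma(X,\mathcal F)$ is represented by a bounded complex of finitely generated free modules. One then says that the cohomology has a *normal integral basis*.

For rings of integers, Taylor [T1] determined $\bar\chi(X,\mathcal O_X)$. It vanishes when $|G|$ is odd. Burns and Chinburg [BC] computed the action of the Cassou-Noguès–Taylor operations on classes of ideals, and Köck [K] interpreted their formula as an Adams–Riemann–Roch theorem. Köck observed [K, Remark 5.9] that the general geometric theorem gives an identity only in a completed representation ring, whereas the arithmetic formula concerns the class group itself.

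The central problem is to control $\bar\chi$ in the class group in every dimension. Three conjectures make this precise. In them, $X$ is flat of relative dimension $d$.

**Conjecture L** (input localization, [CPT, Conjecture 1.1(a)]). There are integers $N$, depending only on $d$, and $\delta$, depending only on $|G|$, such that for tame actions $\gcd(N,|G|)^\delta\,\bar\chi(X,\mathcal F)$ depends only on the pair $(\mathfrak X,\mathcal F|_{\mathfrak X})$.

**Conjecture F** ([P2, §1]). There is an integer $Q(d)$ such that $\bar\chi(X,\mathcal F)=0$ for every free action of a group of order prime to $Q(d)$.

**Conjecture V** ([P2, §1]). If Vandiver's conjecture fails for $p$, there is a free action of $\mathbb Z/p$ with $d<p-1$ and $\bar\chi(X,\mathcal O_X)\ne0$.

The best previous results are the following.

* Pappas [P1, P2] proved F for groups with abelian Sylow subgroups. He also showed that Vandiver's conjecture for $p$ implies $\bar\chi=0$ for free $\mathbb Z/p$-actions with $d<p-1$.
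* Chinburg, Pappas and Taylor [CPT] proved L when $G$ is abelian, $X$ is normal, $X/G$ is regular and the branch locus avoids the primes dividing $|G|$.
* For $d=1$, Pappas [P3] proved F with $Q(1)=6$, and a slightly weakened form of L under further conditions on $X$ and $X/G$.

To my knowledge, F and L were open for every $d\ge2$, V was open, and no free action of a group of odd order with $\bar\chi\neq0$ was known.

### 1.2 Results

We prove all three conjectures. Put
$$N_d=2\prod_{j=1}^d|K_{2j}(\mathbb Z)|.$$

**Theorem 1.** *Let $G$ be any finite group acting tamely on projective schemes $X_1,X_2$ over $\mathbb Z$ whose generic fibres have dimension at most $d$. Let $\mathcal F_1,\mathcal F_2$ be coherent $G$-sheaves such that the pairs $(\mathfrak X_j,\mathcal F_j|_{\mathfrak X_j})$ are $G$-isomorphic. Then every prime dividing the order of $\bar\chi(X_1,\mathcal F_1)-\bar\chi(X_2,\mathcal F_2)$ divides $\gcd(N_d,|G|)$. Hence Conjectures L and F hold with $N=Q(d)=N_d$.*

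We have $K_2(\mathbb Z)=K_{10}(\mathbb Z)=\mathbb Z/2$ and $K_4(\mathbb Z)=K_6(\mathbb Z)=K_8(\mathbb Z)=0$ (see [DEKM] for $K_8$). So for $d\le5$, every unramified Galois cover of odd degree has a normal integral basis. This fails in large dimension.

**Theorem 2.** *Let $p$ be an odd prime.*

*(a) Vandiver's conjecture holds for $p$ if and only if $\bar\chi(X,\mathcal F)=0$ for all free $\mathbb Z/p$-actions and all $\mathcal F$. If it fails, there is a counterexample of relative dimension less than $p-1$.*

*(b) The prime $p$ is regular if and only if $\bar\chi(X,\mathcal F)=0$ for all free actions of all $p$-groups and all $\mathcal F$. If $p$ is irregular, there is a counterexample with $G=\mathbb Z/p^2$.*

*In both counterexamples one can take $X$ flat, $X/G$ integral and $\mathcal F=\mathcal O_X$.*

For example, there is an unramified $\mathbb Z/37^2$-cover with no normal integral basis.

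These theorems come from a Riemann–Roch formula and a realization theorem. To state them, let $G$ be a $p$-group with $p$ odd. By Roquette's theorem, $\mathbb QG$ is the product of $\mathbb Q$ and matrix algebras over fields $L=\mathbb Q(\zeta_{p^m})$ with $m\geq1$. Let $Z$ be the product of these fields $L$. We use two groups.

* $\mathcal D$ is the Grothendieck group of finite $G$-modules of order prime to $p$, modulo the classes $[\mathbb F_\ell G]$. It is the group of fractional ideals of $Z$ prime to $p$, written additively.
* $\mathcal X(G)=\prod_L\mathcal X(L)$, where $\mathcal X(L)$ is the inverse limit over $M$ of the $p$-parts of the ray class groups of $L$ modulo $p^M$.

The natural map $\mathcal D\to\mathrm{Cl}(\mathbb ZG)$, $\mathfrak a\mapsto[\mathfrak a]$, factors through such a ray class group. It therefore induces a map $\mathcal X(G)\to \mathrm{Cl}(\mathbb ZG)$.

For $k$ prime to $p$, write $\sigma_k$ for the automorphism $\zeta\mapsto\zeta^k$. On $\mathrm{Cl}(\mathbb ZG)$ it induces the Cassou-Noguès–Taylor operation. A superscript $(i)$ denotes the eigenspace for the $i$-th power of the Teichmüller character.

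A tame action of $G$ is free over $\mathbb Z_{(p)}$, because $X'$ is proper and misses the fibre at $p$. Let $y\in G_0(G,X)$, the Grothendieck group of coherent $G$-sheaves. By Lemma 2.1, for large $n$ we can write $(|G|-[\mathbb ZG])^ny=i_*y'$. Define the *Lefschetz divisor*
$$\theta(y)=|G|^{-n}\chi(X',y')\in\mathcal D[1/p].$$
It is well defined by the same lemma, since $[\mathbb ZG]$ acts as zero on $\mathcal D$. It vanishes for free actions.

**Theorem 3.** *Let $G$ be a $p$-group with $p$ odd, acting tamely on $X$ with $\dim X_{\mathbb Q}\le d$. Let $y\in G_0(G,X)$.*

*(a) If $\theta(y)\in\mathcal D$, then $\bar\chi(y)-[\theta(y)]$ is the image of a torsion element of $\sum_i\mathcal X(G)^{(i)}$. The sum is over those $i$ with $2\le i\le d+1$ and $p\mid |K_{2i-2}(\mathbb Z)|$. In particular, $\bar\chi(y)=[\theta(y)]$ if $p\nmid N_d$.*

*(b) Let $\Pi_k=\prod_{i=1}^{d+1}(\sigma_k-k^i)$, with $k$ prime to $p$. For every $y$ we have $\Pi_k\theta(y)\in\mathcal D$ and $\Pi_k\bar\chi(y)=[\Pi_k\theta(y)]$.*

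Part (b) is a formula of Burns–Chinburg–Köck type. Pappas [P3] proved related identities under regularity assumptions. The main new statement is (a). Its error term really occurs:

**Theorem 4.** *Let $G$ be a cyclic $p$-group with $p$ odd. The set of classes $\bar\chi(X,\mathcal O_X)$ of free actions on flat projective schemes is exactly the image of the torsion subgroup of $\mathcal X(G)$.*

We do not determine the $2$-primary part of $\bar\chi$ when $|G|$ is even. Nor do we settle the companion "output localization" conjecture [CPT, Conjecture 1.1(b)]. We do show in §7 that it would imply that there are only finitely many Wolstenholme primes, contrary to the usual expectation.

**Method.** After inverting $p$, the determinant of cohomology has a canonical trivialization, which plays the role of a Gauss sum (§3). The difficulty for non-abelian groups is to prove that it satisfies the congruences at $p$ that define the class group. We deduce these from Galois codescent for topological cyclic homology (§4). The examples come from a $K_0$-theoretic version of the Godeaux–Serre construction (§6).

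### 1.3 Arithmetic facts used

Let $G$ be a $p$-group with $p$ odd. For a finite unramified extension $W$ of $\mathbb Z_p$, let $\mathrm{Det}(W)\subset (Z\otimes W)^\times$ be the group of reduced norms of units of $WG$ of augmentation $1$. Let $U$ be the unit group of the maximal order of $Z\otimes\mathbb Z_p$, and put
$$C=(\mathcal D\times U)/\{(\operatorname{div}c,\,c):c\in Z^\times\cap U\}.$$
This group maps to $\mathcal X(G)$. Let $A$ be the $p$-part of the class group of $\mathbb Q(\zeta_p)$.

* **(A1)** $\mathrm{Cl}(\mathbb ZG)=C/\mathrm{Det}(\mathbb Z_p)$, compatibly with the maps from $\mathcal D$. This is Fröhlich's description [T2, Ch. 1]. For $G=\mathbb Z/p$ this group is the class group of $\mathbb Q(\zeta_p)$ (Rim).
* **(A2)** $\mathrm{Det}(W)\cap U=\mathrm{Det}(\mathbb Z_p)$. This is Taylor's fixed point theorem [T2, Ch. 8].
* **(A3)** $\mathrm{Det}(W)$ is stable under $\sigma_k\otimes1$ (Cassou-Noguès and Taylor, see [T2, Ch. 9]).
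* **(A4)** For $j\ge1$, $K_{2j}(\mathbb Z)$ is finite and $K_{2j}(\mathbb Z)/p\cong(A/p)^{(-j)}$. See [JKPSZ, Theorem 5.1].
* **(A5)** Let $A_\infty$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $L_\infty=\mathbb Q(\mu_{p^\infty})$. If $A^{(j)}=0$, then $A_\infty^{(j)}=0$. This follows from [W, Proposition 13.22] and Nakayama's lemma.

## 2. Localization

The following lemma is a version of the Segal–Thomason concentration argument that also applies to formal schemes.

**Lemma 2.1.** *Let $X$ be a projective $G$-scheme over a Noetherian ring. Let $\beta=[\Lambda]-[\Lambda']$, where $\Lambda$ and $\Lambda'$ are $\mathbb ZG$-lattices of equal rank. Then a power of $\beta$ kills the kernels and cokernels of*
$$G_n(G,X')\to G_n(G,X)\qquad\text{and}\qquad G_n(G,X')\to K_n(\mathrm{Coh}_G\,\mathfrak X)$$
*for all $n$. In particular, $\beta$ is nilpotent on $G_*(G,X)$ if the action is free.*

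*Proof.* On $X\setminus X'$, the sheaves $\mathcal O\otimes\Lambda$ and $\mathcal O\otimes\Lambda'$ descend to vector bundles of equal rank on the quotient. So $X\setminus X'$ is a union of $G$-stable open sets $V_1,\dots,V_k$ on each of which they are $G$-isomorphic. Let $\mathcal J_j$ be the ideal of $X\setminus V_j$. Extending the graph of the isomorphism on $V_j$ gives a coherent $G$-sheaf $\mathcal E_j$ with maps
$$\mathcal O\otimes\Lambda\leftarrow\mathcal E_j\to\mathcal O\otimes\Lambda'$$
whose kernels and cokernels are killed by a power of $\mathcal J_j$.

Let $\mathcal C_0$ be $\mathrm{Coh}_GX$ or $\mathrm{Coh}_G\mathfrak X$. Let $\mathcal C_j$ be the Serre subcategory of objects killed by a power of $\mathcal J_1+\dots+\mathcal J_j$. Tensoring the maps above with an object of $\mathcal C_{j-1}$ gives maps with kernels and cokernels in $\mathcal C_j$. So the exact functors $-\otimes\Lambda$ and $-\otimes\Lambda'$ are isomorphic on $\mathcal C_{j-1}/\mathcal C_j$.

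By Quillen's localization sequences, $\beta^k$ kills $K_*(\mathcal C_0/\mathcal C_k)$. By dévissage, $K_*(\mathcal C_k)=G_*(G,X')$. One more localization sequence finishes the proof. ∎

**Corollary 2.2.** *In the situation of Theorem 1, a power of $\beta$ kills $\bar\chi(X_1,\mathcal F_1)-\bar\chi(X_2,\mathcal F_2)$. If $G$ is a $p$-group with $p$ odd, then $\theta(\mathcal F_1)=\theta(\mathcal F_2)$.*

*Proof.* The given isomorphism identifies $X_1'$ with $X_2'$. Write $\beta^n[\mathcal F_j]=i_{j*}y_j'$. Completion is exact, so $y_1'-y_2'$ maps to zero in $K_0(\mathrm{Coh}_G\mathfrak X_1)$. After increasing $n$ we may therefore take $y_1'=y_2'$. Both claims follow, the second with $\beta=|G|-[\mathbb ZG]$. ∎

## 3. The Kummer invariant

In §§3 and 4, $G$ is a $p$-group with $p$ odd, acting tamely on $X$, and $\dim X_{\mathbb Q}\le d$. The letter $R$ denotes $\mathbb Z$, $\mathbb Z_{(p)}$, a finite unramified extension of $\mathbb Z_p$, or a number field.

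For a spectrum $E$, put $E_{\rm tor}=\mathrm{fib}(E\to E[1/p])$. This functor turns mod $p$ equivalences into equivalences.

### 3.1 Construction

Let $\mathbf G(X_R)$ be the $K$-theory spectrum of coherent $G$-sheaves on $X_R$. Let $\rho$ be the functor $\mathbb ZG\otimes-$, with the diagonal action. There is a commutative square
$$
\begin{array}{ccc}
\mathbf G(X_R)&\xrightarrow{\ \rho\ }&\mathbf G(X_R)\\
\downarrow&&\downarrow\\
K(R)&\xrightarrow{\ RG\otimes_R-\ }&K(RG).
\end{array}\tag{1}
$$
Both vertical maps are $R\Gamma$, and the left one forgets the action. For $H^\bullet=R\Gamma(X_R,\mathcal F)$, the square commutes by the isomorphism $g\otimes c\mapsto g\otimes gc$. This is the unique $G$-map that is the identity on $1\otimes H^\bullet$.

Taking horizontal cofibres gives a map
$$\bar{\mathbf G}(X_R)\to\bar K(R),$$
compatible with flat extension of $R$. The augmentation splits the bottom row of (1). Thus $\bar K_0(\mathbb Z)=\mathrm{Cl}(\mathbb ZG)$ and $\bar K_1(\mathbb Q)=Z^\times$.

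Now suppose $R\ne\mathbb Z$. The action on $X_R$ is then free, so $\rho-|G|$ is nilpotent on homotopy groups by Lemma 2.1. Hence
$$\bar{\mathbf G}(X_R)[1/p]=0.\tag{2}$$
Also $\bar K_0(R)$ is torsion free. It is zero if $R$ is not a field, since $RG$ is then local. We obtain a homomorphism
$$\kappa_R:\ G_0(G,X_R)\to\pi_0\bar{\mathbf G}(X_R)=\pi_0\bar{\mathbf G}(X_R)_{\rm tor}\to\pi_0\bar K(R)_{\rm tor}=\bar K_1(R)\otimes\mathbb Q_p/\mathbb Z_p ,$$
compatible with extension of $R$.

**Lemma 3.1.** *For $y\in G_0(G,X)$ there are $\mathfrak s\in\mathcal D$, a power $q$ of $p$, and $b\in\bar K_1(\mathbb Z_{(p)})$ such that*
$$[\mathfrak s]=\bar\chi(y),\qquad \operatorname{div}b=q\,(\theta(y)-\mathfrak s),\qquad \kappa_{\mathbb Z_{(p)}}(y)=\pm\, b\otimes\tfrac1q .$$

*Proof.* By the localization theorem, the fibre of $\bar K(\mathbb Z)\to\bar K(\mathbb Z_{(p)})$ has $\pi_0=\mathcal D$, and the boundary map from $\bar K_1(\mathbb Z_{(p)})$ is $\pm\operatorname{div}$.

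Represent $y$ by a point of $\Omega^\infty\mathbf G(X)$, with image $x$ in $\Omega^\infty\bar K(\mathbb Z)$. Since $\bar K_0(\mathbb Z_{(p)})=0$, we can choose a path $s$ from $0$ to $x$ in $\bar K(\mathbb Z_{(p)})$. The pair $(x,s)$ defines an element $\mathfrak s\in\mathcal D$ with $[\mathfrak s]=\bar\chi(y)$.

By (2) there is also a canonical path $\tau$ from $0$ to $x$ in $\bar K(\mathbb Z_{(p)})[1/p]$. The pair $(x,\tau)$ defines an element $\theta'(y)\in\mathcal D[1/p]$. The loop $\tau-s$ is an element of $\bar K_1(\mathbb Z_{(p)})[1/p]$. Up to sign, it represents $\kappa_{\mathbb Z_{(p)}}(y)$ and has divisor $\theta'(y)-\mathfrak s$.

It remains to show that $\theta'=\theta$. By construction, $\theta'$ is the composite
$$G_0(G,X)\to\pi_0\bar{\mathbf G}(X)[1/p]\cong\pi_0\,\mathrm{fib}\big(\bar{\mathbf G}(X)\to\bar{\mathbf G}(X_{\mathbb Z_{(p)}})\big)[1/p]\to\mathcal D[1/p].$$
So it is additive, it kills the image of $\rho$, and it sends $i_*y'$ to $\chi(X',y')$. These three properties determine $\theta$. ∎

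### 3.2 Weights

Let $F=\mathbb Q(\mu_{|G|})$, and let $I_G$ be the group of virtual characters of degree zero. Then $\bar K_1(F)=\mathrm{Hom}(I_G,F^\times)$. So for $y\in G_0(G,X)$, the invariant $\kappa_F(y)$ is a homomorphism $I_G\to F^\times\otimes\mathbb Q_p/\mathbb Z_p$. It is Galois equivariant, because it comes from $\kappa_{\mathbb Q}(y)$.

The next statement is the analogue for $\kappa$ of the eigenspace theorem in [P3].

**Proposition 3.2.** *The operator $\Pi_k$ kills every value of $\kappa_F(y)$.*

*Proof.* We first prove two compatibilities. Let $H$ be a subgroup, let $\psi\in I_H$, and let $\kappa^H$ be the invariant over $F$ for the action of $H$.

*Restriction.* Write $G=\bigsqcup_j Hg_j$. The rule $hg_j\otimes m\mapsto h\otimes(m)_j$ identifies the restriction of each horizontal functor in (1) with $[G:H]$ copies of the corresponding functor for $H$. These identifications respect the isomorphism $g\otimes c\mapsto g\otimes gc$, provided we identify the $j$-th copy of $H^\bullet$ with itself through $g_j$. So restriction extends to a map of squares and commutes with $\kappa$. Restriction on $K_1$ is dual to induction of characters, so
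$$\kappa_F(y)(\mathrm{Ind}_H^G\psi)=\kappa^H(y)(\psi).\tag{3}$$

*Twisting.* Let $\phi$ be a linear character of $H$. Tensoring with $\phi^{-1}$ commutes with $\rho$ and does not change the underlying complex $H^\bullet$. It extends to a self-map of the square (1) for $H$ that is the identity on $K(F)$. Indeed, each isomorphism involved is the unique equivariant one that is the identity on $1\otimes H^\bullet$. Hence, for all $z\in G_0(H,X_F)$,
$$\kappa^H(z\phi^{-1})(\psi)=\kappa^H(z)(\psi\phi).\tag{4}$$

On $G_0(H,X_F)=G_0(X_F/H)$, the character $\phi^{-1}$ acts as a line bundle. So $\phi^{-1}-1$ lowers the filtration by dimension of support, and $(\phi^{-1}-1)^{d+1}$ acts as zero. By (4), $\kappa^H(y)$ vanishes on $(\phi-1)^{d+2}\mathbb Z[\phi]$.

Since $\sigma_k\phi=\phi^k$, the operator $\sigma_k-k^i$ maps $(\phi-1)^i\mathbb Z[\phi]$ into $(\phi-1)^{i+1}\mathbb Z[\phi]$. By equivariance, $\Pi_k$ therefore kills $\kappa^H(y)(\phi-1)$. By the degree-zero form of Brauer's induction theorem, the characters $\mathrm{Ind}_H^G(\phi-1)$ generate $I_G$. Now apply (3). ∎

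## 4. The congruence at $p$

**Theorem 4.1.** *Let $W$ be the unramified extension of $\mathbb Z_p$ of degree $|G|$. Then $\kappa_W(y)=0$ for every $y\in G_0(G,X_{\mathbb Z_p})$.*

In this section we write $X$ for $X_{\mathbb Z_p}$. The quotient map $\pi:X\to Y=X/G$ is then a $G$-torsor.

We write $TC$ for $p$-completed topological cyclic homology, regarded as a functor on small idempotent-complete stable $\infty$-categories. We use the following facts.

* **(T1)** There is a natural trace $K\to TC$ [BGT], and $TC$ satisfies Zariski descent on schemes [BM].
* **(T2)** The functor $TC/p$ commutes with colimits of connective cyclotomic spectra. For a ring, $TC$ has no homotopy below degree $-1$ [CMM, Theorem 2.7 and Lemma 2.5].
* **(T3)** If $B\to B_1$ is étale, then $THH(B_1)\simeq THH(B)\otimes_BB_1$ [GH].
* **(T4)** Let $R$ be a finite unramified extension of $\mathbb Z_p$. For a module-finite $R$-algebra, not necessarily commutative, the trace identifies $p$-completed $K$-theory with $TC$ in degrees $\ge0$ [HM]. Moreover $TC_{-1}(R)=TC_{-1}(R/p)=\mathrm{coker}(\mathrm{Frob}-1:R\to R)$, naturally in $R$ ([HM] and [CMM, Theorem A]).

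For a category $\mathcal C$ with $G$-action, let $\mathcal C_{hG}$ be its homotopy orbits, as in [CMNN]. Concretely, this is the category of compact objects in $\mathrm{Ind}(\mathcal C)^{hG}$, and $\mathcal C\to\mathcal C_{hG}$ is induction. We need two cases.

* For $\mathrm{Perf}(R)$ with trivial action, this functor is $RG\otimes_R-:\mathrm{Perf}(R)\to\mathrm{Perf}(RG)$.
* For $\mathrm{Perf}(X)$, it is $\pi_*:\mathrm{Perf}(X)\to\mathrm{Perf}(Y)$, by Galois descent.

**Lemma 4.2.** *The natural map $TC(X)_{hG}\to TC(Y)$ is an equivalence modulo $p$.*

*Proof.* By (T1) we may assume that $Y=\mathrm{Spec}\,B$ and $X=\mathrm{Spec}\,B'$. By (T2) it suffices to show that $THH(B')_{hG}\to THH(B)$ is an equivalence.

This is a map of $THH(B)$-modules, because $\pi_*$ is $\mathrm{Perf}(B)$-linear. The functor $THH$ preserves relative tensor products. So extending scalars to $THH(B')$ gives the corresponding map for the torsor pulled back along $B\to B'$. By (T3), this extension of scalars is faithfully flat. The pulled-back torsor is trivial, so its category of perfect complexes is $\prod_G\mathrm{Perf}(B')$ with $G$ permuting the factors. In that case the assertion is clear. ∎

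*Proof of Theorem 4.1.* For a category $\mathcal C$ with $G$-action, define
$$Q^K(\mathcal C)=\mathrm{cofib}\big(K(\mathcal C)\to K(\mathcal C_{hG})\big),\qquad Q^{h}(\mathcal C)=\mathrm{cofib}\big(TC(\mathcal C)\to TC(\mathcal C)_{hG}\big).$$
Define $Q^{TC}$ in the same way as $Q^K$. There are natural maps $Q^K\to Q^{TC}\leftarrow Q^h$. We have
$$Q^K(\mathrm{Perf}\,R)=\bar K(R),\qquad Q^h(\mathrm{Perf}\,R)=TC(R)\otimes\Sigma^\infty BG,$$
where $\Sigma^\infty BG$ is the reduced suspension spectrum.

We may assume $y=[\mathcal F]$. Since $X$ is proper and $\mathbb Z_p$ is regular, there is a $G$-equivariant functor
$$\Psi=R\Gamma(X,\mathcal F\otimes^L-):\mathrm{Perf}(X)\to\mathrm{Perf}(\mathbb Z_p).$$
The functor $\Psi_{hG}:\mathrm{Perf}(Y)\to\mathrm{Perf}(\mathbb Z_pG)$ sends $\mathcal E$ to $R\Gamma(X,\mathcal F\otimes^L\pi^*\mathcal E)$.

*Step 1: $\kappa_{\mathbb Z_p}(y)$ comes from $\pi_0Q^K(\mathrm{Perf}\,X)_{\rm tor}$.* Let $E$ be the cofibre of $\pi_*\pi^*:K(Y)\to K(Y)$. This map is multiplication by $[\pi_*\mathcal O_X]$, which is $|G|$ plus a nilpotent element. Hence $E=E_{\rm tor}$.

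The functor $\mathcal E\mapsto\mathcal F\otimes^L\pi^*\mathcal E$ intertwines $\pi_*\pi^*$ with $\rho$. It gives a map $E\to\bar{\mathbf G}(X)$ sending $[\mathcal O_Y]$ to $y$. The composite $E\to\bar K(\mathbb Z_p)$ also factors as
$$E\to Q^K(\mathrm{Perf}\,X)\xrightarrow{\ \Psi\ }\bar K(\mathbb Z_p).$$
Here the first map is given by $\pi^*$ on sources and the identity on targets. The two descriptions agree because both identify $\Psi_{hG}(\pi_*\pi^*\mathcal E)$ with the complex induced from its summand $1\otimes\Psi(\pi^*\mathcal E)$. This proves Step 1.

*Step 2: lifting to $Q^h$.* By Lemma 4.2, the map $Q^h(\mathrm{Perf}\,X)_{\rm tor}\to Q^{TC}(\mathrm{Perf}\,X)_{\rm tor}$ is an equivalence. By Step 1 and naturality, the trace of $\kappa_{\mathbb Z_p}(y)$ comes from $\pi_0Q^h(\mathrm{Perf}\,\mathbb Z_p)_{\rm tor}$.

*Step 3: passing to $W$.* The spectrum $\Sigma^\infty BG$ vanishes after inverting $p$. It has no homotopy below degree $1$, and $\pi_1=G^{\rm ab}$. By (T2), for $R=\mathbb Z_p$ or $W$,
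$$\pi_0Q^h(\mathrm{Perf}\,R)_{\rm tor}=TC_{-1}(R)\otimes G^{\rm ab}.$$
By (T4), the trace from $R$ to $\mathbb Z_p$ identifies $TC_{-1}(R)$ with $\mathbb Z_p$. The map $TC_{-1}(\mathbb Z_p)\to TC_{-1}(W)$ is then multiplication by $[W:\mathbb Z_p]=|G|$. It becomes zero after tensoring with $G^{\rm ab}$.

So $\kappa_W(y)$ maps to zero in $\pi_0Q^{TC}(\mathrm{Perf}\,W)_{\rm tor}$. By (T4), applied to $W$ and $WG$, the map from $\pi_0\bar K(W)_{\rm tor}$ to this group is an isomorphism. Hence $\kappa_W(y)=0$. ∎

## 5. Proofs of Theorems 3 and 1

*Proof of Theorem 3.* Take $\mathfrak s,q,b$ as in Lemma 3.1, and write $\theta=\theta(y)$. We also write $b$ for its reduced norm in $Z^\times\cap U$. By Theorem 4.1, after replacing $(b,q)$ by $(b^{p^r},qp^r)$ for a large $r$, we have
$$\operatorname{div}b=q(\theta-\mathfrak s),\qquad b=u^q\quad\text{with } u\in\mathrm{Det}(W).\tag{5}$$
For a component $L$ of $Z$, the component $u_L$ lies in an unramified extension of the completion $L_{\mathfrak p}$ at the unique prime above $p$. The extension $L_\infty/L$ is totally ramified at $\mathfrak p$.

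*(b).* By Proposition 3.2, each component of $\Pi_kb$ has a $q$-th root in $L_\infty$. So each component of $v=\Pi_ku$ lies in $L_\infty$. It also lies in an unramified extension of $L_{\mathfrak p}$, and hence lies in $L$.

Thus $v\in Z^\times\cap U$ and $\operatorname{div}v=\Pi_k\theta-\Pi_k\mathfrak s$. In particular $\Pi_k\theta\in\mathcal D$. By (A3) and (A2), $v\in\mathrm{Det}(\mathbb Z_p)$. So $[\operatorname{div}v]=0$ by (A1), which proves (b).

*(a).* Assume $\theta\in\mathcal D$, and put $L'=L(\mu_q)$. By (5), the abelian extension $L'(b_L^{1/q})/L'$ is unramified everywhere. The prime of $L'$ above $p$ is principal, so it splits completely in this extension. Hence $u_L$ lies in the completion of $L'$. That completion is totally ramified over $L_{\mathfrak p}$, so $u_L\in L_{\mathfrak p}$. By (A2), $u\in\mathrm{Det}(\mathbb Z_p)$.

Let $\xi\in C$ be the class of $(\theta-\mathfrak s,u)$. Then $q\xi=0$ by (5). By (A1), the image of $\xi$ in $\mathrm{Cl}(\mathbb ZG)$ is $[\theta]-\bar\chi(y)$. It remains to find the eigenspaces in which $\xi$ lies.

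A $p$-power torsion element of $C$ is represented by a pair $(\mathfrak a,w)$ such that, for some power $q'$ of $p$, we have $c=w^{q'}\in Z^\times$ and $\operatorname{div}c=q'\mathfrak a$. Send it to the Kummer characters of the elements $c_L\otimes 1/q'$ over $L_\infty$. These characters are everywhere unramified, so we get a Galois equivariant homomorphism
$$C[p^\infty]\to\prod_L\mathrm{Hom}(A_\infty,\mu_{p^\infty}).\tag{6}$$
This map is injective. Indeed, if all the characters vanish, then $w_L\in L_\infty\cap L_{\mathfrak p}=L$ for every $L$, and $\mathfrak a=\operatorname{div}w$.

By Proposition 3.2 and (6), $\Pi_k\xi=0$. Choose $k$ of order $p-1$ modulo $p|G|$. On the $j$-th eigenspace, $\Pi_k$ acts by a $p$-adic unit unless $j\equiv i\pmod{p-1}$ for some $1\le i\le d+1$. So only these eigenspaces occur in $\xi$.

By (6) and (A5), $\xi^{(i)}=0$ unless $A^{(1-i)}\neq0$. Since $A^{(0)}=0$, this excludes $i=1$. For $i\ge2$, the condition is equivalent to $p\mid|K_{2i-2}(\mathbb Z)|$ by (A4). The image of $-\xi$ in $\mathcal X(G)$ is the required element. ∎

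*Proof of Theorem 1.* Let $x=\bar\chi(X_1,\mathcal F_1)-\bar\chi(X_2,\mathcal F_2)$. Let $p$ be a prime not dividing $\gcd(N_d,|G|)$, and let $H$ be a Sylow $p$-subgroup of $G$.

We claim that $\mathrm{Res}^G_Hx=0$. This is clear if $H=1$. Otherwise $p\nmid N_d$, so $p$ is odd. The formal pairs for $H$ are obtained from those for $G$ by further completion, so they are isomorphic. By Corollary 2.2, the class $y=[\mathcal F_1]-[\mathcal F_2]$ on the $H$-scheme $X_1\sqcup X_2$ has $\theta(y)=0$. Theorem 3(a) gives the claim.

Now take $\beta=[G:H]-[\mathbb Z[G/H]]$. We have $[\mathbb Z[G/H]]\,x=\mathrm{Ind}\,\mathrm{Res}\,x=0$, so $\beta x=[G:H]x$. By Corollary 2.2, a power of $[G:H]$ kills $x$. So the order of $x$ is prime to $p$.

Class groups are finite, and there are finitely many groups of each order. Hence a suitable $\delta$ exists, and Conjecture L follows. Conjecture F is the case $X_2=\emptyset$. ∎

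## 6. Constructing covers with a given class

In this section $G$ is an abelian $p$-group, $\mathcal O$ is the ring of integers of a number field, and $S$ is a finite set of primes with $p\notin S$.

**Lemma 6.1.** *Suppose $G$ acts freely on $X[1/S]$. Then $\bar\chi(X,\mathcal F)$ is an integer combination of classes of finite modules supported on $S$ and of classes $\bar\chi(X_1,\mathcal O_{X_1})$, where $X_1\subset X$ is closed, $G$-stable and flat, and $X_1/G$ is integral.*

*Proof.* The group $G_0(G,X[1/S])=G_0(X[1/S]/G)$ is generated by the classes of integral subschemes. So it suffices to show that a free action over a finite field $\mathbb F_\ell$ contributes zero.

By Lemma 2.1, the Euler characteristic of such an action in $K_0(\mathbb F_\ell G)/\langle\mathbb F_\ell G\rangle$ is killed by a power of $|G|$. This group is torsion free, and $\mathbb F_\ell G$ has trivial class in $\mathrm{Cl}(\mathbb ZG)$. ∎

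Let $\mathcal D_{\mathcal O}$ be the Grothendieck group of finite $\mathcal OG$-modules of order prime to $p$. It is the group of invertible ideals of $\mathcal O[1/p]G$. Let $\langle S\rangle$ be the subgroup supported on $S$.

For $M\geq1$, let $\mathcal P_M$ be the subgroup generated by the modules $\mathcal OG/\alpha$ with $\alpha\in1+p^M\mathcal OG$. It has two properties.

* It is stable under tensor product with an $\mathcal OG$-lattice $\Lambda$, because the determinant of $1\otimes\alpha$ on the projective module $\Lambda\otimes_{\mathcal O}\mathcal OG$ lies in $1+p^M\mathcal OG$.
* It contains every ideal that is trivial in the ray class group modulo $p^M|G|$, because $|G|$ multiplies the maximal order into $\mathcal OG$.

**Proposition 6.2.** *Let $P$ be a projective $G$-scheme over $\mathcal O$, not assumed tame. Assume the following.*

* *The non-free locus $P'$ is finite and flat over $\mathcal O$, and lies in a $G$-stable affine open set.*
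* *There is a fixed section $z$ along which $P$ is smooth, with conormal lattice $\mathcal N$, and $z[1/p]$ is open in $P'[1/p]$.*

*Then there is an integer $M$, independent of $S$, with the following property. Let $t\in\mathcal D_{\mathcal O}$ satisfy $\lambda_{-1}(\mathcal N)\,t\in\mathcal P_M+\langle S\rangle$. Then the class of $t$ in $\mathrm{Cl}(\mathbb ZG)$ is an integer combination of classes $\bar\chi(X,\mathcal F)$, where $X\subset P$ is closed, $G$-stable and disjoint from $P'[1/S]$.*

Each such $X$ is tame, and free over $\mathbb Z[1/S]$. If $P$ is irreducible, then $\dim X_{\mathbb Q}<\dim P_{\mathbb Q}$.

*Proof.* Let $e$ be the idempotent of $z[1/p]$ in $P'[1/p]$. Choose $M$ so that $p^{M-1}e$ is a regular function on $P'$.

Let $\mathrm{Spec}\,B$ be the given affine open set with $S$ inverted, and let $J\subset B$ be the ideal of $P'$. Put
$$\bar B=B/J,\qquad \tilde B=(1+J^G)^{-1}B.$$
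We write $\#$ for twisted group rings. Let $E\subset\mathrm{Cl}(\mathbb ZG)$ be the subgroup generated by the classes $\bar\chi(X,\mathcal F)$ in the statement.

*Step 1: $\bar\chi$ induces a homomorphism $K_0(\tilde B\#G)\to\mathrm{Cl}(\mathbb ZG)/E$.* The category of finitely generated $\tilde B\#G$-modules is the Serre quotient of $\mathrm{Coh}_GP$ by the sheaves whose support misses $P'[1/S]$. Call a sheaf *admissible* if its image has finite projective dimension over $\tilde B\#G$.

The direct image of an admissible sheaf on $P/G$ has cohomologically trivial stalks. This is automatic outside characteristic $p$ and outside the image of $P'$. At the remaining points it holds because $\tilde B\#G$ is an induced $G$-module. So $\bar\chi$ is defined and additive on admissible sheaves [C].

A map of admissible sheaves that becomes an isomorphism over $\tilde B$ has kernel and cokernel supported away from $P'[1/S]$. It therefore preserves $\bar\chi$ modulo $E$. Every isomorphism in a Serre quotient is a zigzag of such maps, and every short exact sequence lifts. Step 1 now follows from the resolution theorem.

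*Step 2: $K_0(\tilde B\#G)\to K_0(\bar B\#G)$ is injective.* Every element of $1+J$ divides its norm, which lies in $1+J^G$. So $J$ lies in the Jacobson radical of $\tilde B$, and hence in that of $\tilde B\#G$. Projective modules that are isomorphic modulo $J$ are therefore isomorphic.

*Step 3: $z_*t$ vanishes in $K_0(\bar B\#G)$.* Let $T$ be a finite $\mathcal OG$-module of order prime to $p$. The sheaf $z_*T$ is admissible, since $P$ is smooth along $z$ and $|G|$ is invertible on $T$.

Near the support of $T$ we have $P'=z$. So $T\mapsto z_*T[1/S]$ defines a homomorphism $\iota:\mathcal D_{\mathcal O}\to K_0(\bar B\#G)$. Moreover,
$$\mathrm{Tor}_j^{\tilde B}(\bar B,z_*T[1/S])=\textstyle\bigwedge^j\mathcal N\otimes_{\mathcal O}T[1/S].$$
Thus the image of $z_*t$ in $K_0(\bar B\#G)$ is $\iota(\lambda_{-1}(\mathcal N)t)$.

Clearly $\iota$ kills $\langle S\rangle$. For $\alpha\in1+p^M\mathcal OG$, the element $1+(\alpha-1)e$ lies in $\bar B\#G$ and is congruent to $1$ modulo $p$. Right multiplication by it is injective, with cokernel $z_*(\mathcal OG/\alpha)[1/S]$. So $\iota$ kills $\mathcal P_M$ as well. This proves Step 3.

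By Steps 2 and 3, $z_*t=0$ in $K_0(\tilde B\#G)$. By Step 1, the class $[t]=\bar\chi(z_*t)$ lies in $E$. ∎

*Proof of Theorem 4.* One inclusion is Theorem 3(a). For the other, we may assume $G\neq1$. Let $\xi\in\mathcal X(G)$ satisfy $q\xi=0$, and let $H\subset G$ be the subgroup of order $p$.

Take $\mathcal O=\mathbb Z$ and $S=\emptyset$. In the projective space with coordinates $x_0$ and $x_{g,j}$, for $g\in G$ and $1\le j\le r$, let $P$ be defined by the equations
$$x_0^{p-1}\sum_{h\in H}x_{gh,j}+\prod_{h\in H}x_{gh,j}=0\qquad(gH\in G/H,\ 1\le j\le r).$$
The group $G$ fixes $x_0$ and permutes the other coordinates. The non-free geometric points are those fixed by $H$.

At a fixed point with $x_0=0$, we have $x_{gh,j}=c(h)x_{g,j}$ for nonzero scalars $c(h)$. The equations then give $x_{g,j}^p=0$ for all $g$ and $j$, which is impossible.

On the chart $x_0=1$, the fixed locus is given by $x_{gh,j}=x_{g,j}$ and $x_{g,j}(x_{g,j}^{p-1}+p)=0$. It is finite and flat, and the origin $z$ is open in it over $\mathbb Z[1/p]$.

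The linear parts of the equations at $z$ are independent modulo every prime. So $P$ is smooth along $z$, with conormal lattice
$$\mathcal N=\mathcal N_1^{\oplus r},\qquad \mathcal N_1=\mathbb ZG\big/\big(\textstyle\sum_{h\in H}h\big).$$
Thus Proposition 6.2 applies.

The action of lattices on $\mathcal D_{\mathbb Z}$ factors through the rational representation ring. In that ring, $\lambda=\lambda_{-1}(\mathcal N_1)$ has rank zero. Using the Adams operation $\psi^{|G|}$, we get $\lambda^{|G|}\equiv\psi^{|G|}\lambda=0\pmod p$. So we can choose $r$ such that $q$ divides $\lambda_{-1}(\mathcal N)=\lambda^r$.

Let $M$ be the integer attached to this $P$. Choose an ideal $t$ of $Z$, prime to $p$, representing $\xi$ in the ray class group modulo $p^M|G|$. Then $qt\in\mathcal P_M$, and so $\lambda_{-1}(\mathcal N)t\in\mathcal P_M$.

By Proposition 6.2 and Lemma 6.1, the image of $\xi$ is an integer combination of classes $\bar\chi(X,\mathcal O_X)$ of free actions on flat schemes. The class group is finite, so the coefficients may be taken positive. A disjoint union then realizes the class. ∎

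## 7. Vandiver's conjecture, regular primes and output localization

Write $L_m=\mathbb Q(\zeta_{p^m})$. For $G=\mathbb Z/p$ we need control of the dimension.

**Lemma 7.1.** *Let $G=\mathbb Z/p$ and $1\le i\le p-2$. There is an integer $M'$ with the following property. Let $\mathfrak a$ be an integral ideal of $L_1$, prime to $p$, whose class lies in $A^{(i)}[p]$. Suppose that $\mathfrak a^p$ is equivalent, in the ray class group modulo $p^{M'}$, to an ideal supported on $S$. Then $[\mathfrak a]$ is an integer combination of classes $\bar\chi(X,\mathcal F)$ with $\dim X_{\mathbb Q}\le i$ and with free action over $\mathbb Z[1/S]$.*

*Proof.* Let $\mathcal O=\mathbb Z[\zeta_p]$. Let a generator of $G$ act on $\mathbb P^1_{\mathcal O}$ by $w\mapsto\zeta_pw+1$. The fixed locus consists of the sections $\infty$ and $1/(1-\zeta_p)$, which meet only above $p$. It lies in the complement of the orbit of $0$, which is affine.

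Apply Proposition 6.2 to $P=(\mathbb P^1_{\mathcal O})^{i+1}$ and $z=(\infty,\dots,\infty)$, and put $M'=M+1$. Here $\lambda_{-1}(\mathcal N)=(1-\phi)^{i+1}$ for a faithful character $\phi$. We use $\phi$ to identify $Z$ with $L_1$. Set
$$t=\sum_{j=1}^{p-1}j^i\,[\mathcal O/\mathfrak a\otimes\phi^j].$$
The $(i+1)$-st difference of the function $j\mapsto j^i$ on $\mathbb F_p$ is zero. So $\lambda_{-1}(\mathcal N)t$ is a combination of the classes $p[\mathcal O/\mathfrak a\otimes\phi^j]$, and these lie in $\mathcal P_M+\langle S\rangle$.

Finally, the class of $t$ in $\mathrm{Cl}(\mathbb ZG)$ is
$$\sum_{j=1}^{p-1}j^i\sigma_j^{-1}[\mathfrak a]=(p-1)[\mathfrak a]=-[\mathfrak a].\qquad∎$$

*Proof of Theorem 2(a).* Suppose Vandiver's conjecture holds for $p$, that is, $A^{(j)}=0$ for all even $j$. By (A4), only even $i$ occur in Theorem 3(a). For these $i$, the group $\mathcal X(G)^{(i)}$ maps into $A^{(i)}=0$. So $\bar\chi=0$ for all free actions.

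Suppose it fails. Then $A^{(1-i)}\neq0$ for some odd $i$ with $3\le i\le p-2$. By class field theory and Kummer theory, there is an unramified extension $L_1(b^{1/p})/L_1$ of degree $p$ with $b\in(L_1^\times/L_1^{\times p})^{(i)}$.

The principal prime $(1-\zeta_p)$ splits in this extension, so $b$ is a local $p$-th power there. After multiplying $b$ by a $p$-th power, we may assume that $b$ is integral and $b\equiv1\pmod{p^{M'}}$. Then $(b)=\mathfrak a^p$ with $[\mathfrak a]\in A^{(i)}[p]$.

The class $[\mathfrak a]$ is nonzero. Otherwise $b$ would be a unit times a $p$-th power. But every unit is a root of unity times a real unit, so the $i$-th eigenspace of the units modulo $p$-th powers is trivial. Lemmas 7.1 and 6.1, with $S=\emptyset$, now give the required example, of relative dimension at most $i\le p-2$. ∎

*Proof of Theorem 2(b).* If $p$ is regular, then $p\nmid N_d$ for all $d$ by (A4), and Theorem 1 applies.

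Let $p$ be irregular and $G=\mathbb Z/p^2$, so that $Z=L_2\times L_1$. By Theorem 4 and Lemma 6.1, it suffices to find a torsion element of $\mathcal X(L_1)$ with nonzero image in $\mathrm{Cl}(\mathbb ZG)$.

We detect it with a norm congruence, as Kervaire and Murthy do in [KM]. For $f\in\mathbb Z_p[x]$ we have $\prod_{\eta^p=1}f(\eta x)\equiv f(x^p)\pmod p$. Hence
$$N_{L_2/L_1}f(\zeta_{p^2})\equiv f(\zeta_{p^2}^p)\pmod p .$$
By (A1), the rule $(\mathfrak a_2,\mathfrak a_1)\mapsto\mathfrak a_1-N_{L_2/L_1}\mathfrak a_2$ therefore induces a map from $\mathrm{Cl}(\mathbb ZG)$ to the ray class group of $L_1$ modulo $p$. Its composite with $\mathcal X(L_1)\to\mathrm{Cl}(\mathbb ZG)$ is the natural projection.

Since $p$ is irregular, $A^{(1-i)}\ne0$ for some even $i$ with $2\le i\le p-3$ [W, Ch. 5–6]. Take an ideal class of order $p$ in this eigenspace. The $p$-th power of a representing ideal has a generator in $(L_1^\times/L_1^{\times p})^{(1-i)}$. Its $p$-th root generates a nontrivial extension unramified outside $p$. So $\mathcal X(L_1)^{(i)}\ne0$.

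This group is finite, by Brumer's proof of Leopoldt's conjecture for abelian fields [W, Corollary 5.32 and Theorem 13.4]. Choose $\xi\in\mathcal X(L_1)^{(i)}$ not divisible by $p$.

Let $U^n$ be the group of local units congruent to $1$ modulo $(1-\zeta_p)^n$. The kernel of the projection from $\mathcal X(L_1)$ to the ray class group modulo $p$ is the image of $U^{p-1}$. The quotient $U^n/U^{n+1}$ lies in the $n$-th eigenspace, so
$$(U^{p-1})^{(i)}\subset U^{p+1}=(U^2)^p .$$
Hence $\xi$ is not in this kernel, and its image in $\mathrm{Cl}(\mathbb ZG)$ is nonzero. ∎

The output localization conjecture [CPT, Conjecture 1.1(b)] asserts that $\gcd(N,|G|)^\delta\bar\chi(X,\mathcal F)$ is the class of a projective ideal whose index is supported on the primes under $X'$. Here again $N$ depends only on $\dim X$. A *Wolstenholme prime* is a prime $p\geq5$ dividing the numerator of the Bernoulli number $B_{p-3}$. Infinitely many are expected to exist.

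**Proposition 7.2.** *If the output localization conjecture holds in relative dimensions at most $3$, then there are only finitely many Wolstenholme primes.*

*Proof.* Let $p$ be a Wolstenholme prime and $G=\mathbb Z/p$. By Ribet's theorem [W, Theorem 6.18], $A^{(3)}\ne0$. Choose an integral ideal $\mathfrak a$, prime to $p$, whose class has order $p$ in $A^{(3)}$.

Choose a prime ideal $\mathfrak l$ in the ray class of $\mathfrak a^p$ modulo $p^{M'}$, and let $\ell$ be the prime below it. The ideal $\mathfrak l$ and all its conjugates are principal. So every finite $G$-module of $\ell$-power order has trivial class in $\mathrm{Cl}(\mathbb ZG)$.

Apply Lemmas 7.1 and 6.1 with $S=\{\ell\}$. They give a flat tame $G$-scheme $X$ of relative dimension at most $3$, ramified at most over $\ell$, such that $\bar\chi(X,\mathcal O_X)$ has order divisible by $p$. The conjecture then forces $p$ to divide one of the four constants $N$ attached to these dimensions. ∎
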